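\documentclass[a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\numberwithin{equation}{section}

\begin{document}
\title{Apéry Numbers, Saddle Points and the Hadamard Grade}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\paragraph{Abstract}
The Hadamard grade of a power series is the least number of algebraic series of which it is the Hadamard product. Every series of finite grade is the diagonal of a rational function. We show that the converse fails: the generating series of the Apéry numbers has infinite grade. In fact, the Apéry numbers are transcendental over the ring generated, under termwise operations, by all hypergeometric terms and all diagonals in three variables. For every \(r\geq2\) we also give a binomial sum which is a diagonal in \(r+1\) variables and is transcendental over all diagonals in \(r\) variables. The proofs use growth rates, given by the multivariate saddle point method, and a local computation to determine the Galois group of a recurrence, and then compare orders of poles in the adjoint representation.

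\section{Introduction}

The numbers
\[b_n=\sum_{k=0}^n\binom{n}{k}^2\binom{n+k}{k}^2,\]
with which Apéry established the irrationality of \(\zeta(3)\) (see \cite{Apery}, \cite{Poorten}), satisfy
\begin{equation}\label{Rec}
(n+1)^3b_{n+1}=(2n+1)(17n^2+17n+5)b_n-n^3b_{n-1},
\end{equation}
and their growth is given by Cohen's formula
\begin{equation}\label{Cohen}
b_n\sim\frac{(1+\sqrt2)^{4n+2}}{(2\pi n\sqrt2)^{3/2}},\qquad n\to\infty.
\end{equation}
The factor \((\pi n)^{-3/2}\) is what one finds for a product of three coefficient sequences of algebraic series, such as \(\binom{2n}{n}^3\). One may therefore ask whether \(b_n\) is a product of this kind, with three or with any number of factors.

Questions of this type were introduced by Allouche and Mendès France (see \cite{AM}). The Hadamard product of \(\sum f(n)t^n\) and \(\sum g(n)t^n\) is \(\sum f(n)g(n)t^n\), and the \emph{grade} of a series is the least number, finite or infinite, of algebraic series of which it is the Hadamard product. A \emph{diagonal in \(d\) variables} is a sequence
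\[g(n)=[x_1^n\cdots x_d^n]\,R(x_1,\ldots,x_d),\]
or its generating series, where \(R\) is a complex rational function which is regular at the origin. The diagonals in two variables are exactly the algebraic series (see Furstenberg \cite{Furstenberg}), and Hadamard products of diagonals are diagonals. So every series of finite grade is a diagonal, and the basic problem is whether the converse holds.

Rivoal and Roques (see \cite{RR}) bounded the grade of hypergeometric series from below by comparing the Gamma values in their asymptotic expansions. Most of their results, including an example of a globally bounded series of infinite grade, depend on the conjectures of Rohrlich and Lang. More recently, Harder and Kramer-Miller (see \cite{HKM}) used local monodromy to prove unconditionally that every finite grade occurs. They also showed that the class of diagonals in \(d\) variables grows strictly with \(d\), and that \((b_n)\) is not a diagonal in three variables. The lower bound for the grade given by their method is the size of a Jordan block, so it is always finite. To the best of our knowledge, no diagonal has been proved to have infinite grade.

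In this paper we solve this problem, in a form which excludes sums, quotients and algebraic equations as well as products. We identify two sequences if they agree for all large \(n\), and we denote by \(\mathcal S\) the resulting ring, with termwise operations. A \emph{hypergeometric term} is a sequence with \(h(n+1)=a(n)h(n)\) for a nonzero rational function \(a\). For \(d\geq2\), let \(\mathcal H_d\) be the subring of \(\mathcal S\) generated by all hypergeometric terms and all diagonals in \(d\) variables. Then \(\mathcal H_2\subset\mathcal H_3\subset\cdots\), and \(\mathcal H_2\) contains the coefficient sequence of every series of finite grade.

The growth rates we need are given by the method of Neuschel (see \cite{Neuschel}), who writes a binomial sum as an integral over a torus, places the torus through a saddle point, and applies a multivariate saddle point theorem. For the Apéry polynomials \(B_n(z)=\sum_k\binom nk^2\binom{n+k}k^2z^k\) and \(z\in\C\setminus(-\infty,0]\) he obtains, with principal roots,
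\begin{equation}\label{Neu}
B_n(z)\sim\frac{(1+\sqrt z+\sqrt{z+\sqrt z})^2}{2(2\pi n\sqrt{z+\sqrt z})^{3/2}}\left(1+2\sqrt z+2\sqrt{z+\sqrt z}\right)^{2n}.
\end{equation}
The other saddle points arise by changing the branches of the roots. We exploit this symmetry: the value of the integrand at one saddle point determines, by conjugation, all characteristic roots of the recurrence. Together with one local computation, this determines the semisimple part of its Galois group, even when the recurrence is not known explicitly. In Section 2 we turn this into a criterion for algebraic independence (Theorem \ref{CRIT}). It involves an integer which we call the width of a recurrence.

Section 3 collects the auxiliary results. Lemmas \ref{LOG} and \ref{DIAG} bound the width of a diagonal, Lemma \ref{CONT} computes it for binomial sums, and Lemma \ref{EST} is an inequality on the torus. The main results are proved in Section 4. In Theorem \ref{MAIN1} we show that
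\[(b_n)\text{ and }(b_{n+1})\text{ are algebraically independent over }\mathcal H_3.\]
In particular, \(\sum b_nt^n\) has infinite grade. The index three is best possible, because \((b_n)\) is a diagonal in four variables (see Straub \cite{Straub}). Theorem \ref{MAIN2} is a corresponding statement for the Apéry polynomials. Finally, in Theorem \ref{MAIN3} we consider the binomial polynomials
\[Q_n^{(r)}(z)=\sum_{k=0}^n\binom nk^{r+1}z^k,\qquad r\geq2,\]
which are diagonals in \(r+1\) variables. If, for instance, \(z\) is a prime not dividing \(r+1\), then
\[(Q_n^{(r)}(z)),\ldots,(Q_{n+r}^{(r)}(z))\text{ are algebraically independent over }\mathcal H_r.\]
Thus no fixed number of variables suffices to generate all diagonals by sums and Hadamard products. This strengthens the hierarchy theorem for diagonals in \cite{HKM}.

Throughout, the notions of difference Galois theory are those of van der Put and Singer \cite{PS}.

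\section{A saddle point criterion for algebraic independence}

We use the saddle point method in the form of \cite[Theorem 2.1]{Neuschel}. Let \(p\) and \(q\) be holomorphic near the cube \([-\epsilon,\epsilon]^r\), with \(\grad p(0)=0\) and \(q(0)\neq0\). Suppose that \(\Re p\) attains its minimum on the cube only at the origin, and that \(\Hess p(0)\) and its real part are nonsingular. Then, for a suitable branch of the root,
\begin{equation}\label{MSP}
\int\limits_{[-\epsilon,\epsilon]^r}e^{-np(\phi)}q(\phi)\,d\phi\sim\left(\frac{2\pi}n\right)^{r/2}\frac{q(0)}{\sqrt{\det\Hess p(0)}}\,\lambda^n,\qquad\lambda=e^{-p(0)}.
\end{equation}
We call \(\lambda\) the \emph{saddle value}.

Let \(K=\C(s)\), regarded as a subring of \(\mathcal S\). A matrix \(A\in GL_m(K)\) defines the \emph{system} \(Y(s+1)=A(s)Y(s)\) of order \(m\), whose solutions in \(\mathcal S^m\) form a complex vector space \(V(A)\) of dimension \(m\). For \(U\in GL_m(K)\), the system \(U(s+1)A(s)U(s)^{-1}\) is \emph{equivalent} to \(A\). A \emph{subsystem} is a subspace of \(K^m\) stable under \(Y\mapsto A(s)^{-1}Y(s+1)\), so subquotients are the diagonal blocks of equivalent block triangular matrices. The dual system is \(A^*=(A^{-1})^T\), and \(A\otimes A^*\) is the system \(X(s+1)=A(s)X(s)A(s)^{-1}\) on matrices.

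We need the following facts (see \cite[Chapter 1 and Proposition 4.1]{PS}). Let the columns of \(Z\in GL_m(\mathcal S)\) be a basis of \(V(A)\). The \(K\)-automorphisms of the ring \(K[Z,\det Z^{-1}]\) which commute with the shift form an algebraic subgroup \(G\) of \(GL(V(A))\), the Galois group of \(A\). Its group of components \(G/G^0\) is cyclic. Consider the subquotients of all systems built from \(A\) by direct sums, tensor products and duals. Passing to solution spaces is an equivalence, compatible with these operations, between such systems and the finite-dimensional algebraic representations of \(G\). The Galois group of each such system is the image of \(G\).

Next we define the width. Write
\[T_N(s)=A(s+N-1)\cdots A(s-N+1)A(s-N)=s^{-\nu}\bigl(C+\mathcal O(s)\bigr),\qquad s\to0,\]
with \(\nu\in\mathbb Z\) and \(C\neq0\). A matrix in \(GL_m(K)\) is regular and invertible at all but finitely many integers. Hence, for large \(N\), the number \(\nu=\nu(A)\) and the rank \(\rho(A)\) of \(C\) do not depend on \(N\) and are unchanged under equivalence. From the definition we have
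\begin{equation}\label{RULES}
\begin{gathered}
\nu(A\oplus A')=\max\{\nu(A),\nu(A')\},\qquad\nu(A\otimes A')=\nu(A)+\nu(A'),\\
\nu(\Sym^2A)=2\nu(A),\qquad\nu(A')\leq\nu(A)\ \text{ if \(A'\) is a subquotient of \(A\)}.
\end{gathered}
\end{equation}
The \emph{width} of \(A\) is
\[w(A)=\nu(A\otimes A^*)=\nu(A)+\nu(A^*)\geq0,\]
the sum of the orders of the poles of \(T_N\) and \(T_N^{-1}\) at the origin. A sequence has \emph{width at most} \(w\) if it is a component of a solution of a system with \(w(A)\leq w\). Hypergeometric terms have width zero.

\begin{theorem}\label{CRIT}
Let \(\Bbbk\) be a subfield of \(\C\), let \(m\geq2\), and let \(A\in GL_m(\Bbbk(s))\) satisfy \(\rho(A)=1\). Let \(f\) be the first component of a solution, and suppose that, as in \eqref{MSP},
\[f(n)\sim c\,n^\alpha\lambda^n,\qquad c\neq0.\]
Suppose that \(\lambda=\lambda_1\) has degree \(m\) over \(\Bbbk\) and is larger in modulus than its other conjugates \(\lambda_2,\ldots,\lambda_m\). Finally, assume one of the following conditions:
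\begin{itemize}
\item[(a)] The \(m(m-1)\) quotients \(\lambda_i/\lambda_j\), \(i\neq j\), are distinct.
\item[(b)] We have \(m=4\), and \(A(s)^T\Omega(s+1)A(s)=\Omega(s)\) for a skew-symmetric \(\Omega\in GL_4(K)\).
\end{itemize}
If \(0\leq w<w(A)\), then the sequences \((f(n)),\ldots,(f(n+m-1))\) are algebraically independent over the subring of \(\mathcal S\) generated by all sequences of width at most \(w\).
\end{theorem}

\begin{remark}
Widths add under tensor products, so a direct comparison of widths can only bound the number of factors in a product from below by a finite number. The theorem rests on the fact that tensor constructions do not enlarge the Lie algebra of the Galois group.
\end{remark}

\begin{remark}
Up to sign, \(\nu(A)\) is one of the valuation growths introduced by van Hoeij \cite{Hoeij}. The use of a diagonal matrix normalizing the Lie algebra in Step 4 is modelled on the treatment of differential equations by Gabber and Katz (see \cite[Chapter 1]{KatzESDE}). The comparison of Lie algebras in Step 5 follows an idea of Singer \cite{Singer}, and it parallels Deligne's use of the adjoint representation to show that certain Hodge structures do not come from abelian varieties (see \cite{Deligne}).
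\end{remark}

\begin{proof}[Proof of Theorem \ref{CRIT}]
The automorphisms of \(\C\) over \(\Bbbk\) permute the \(\lambda_j\) transitively. No quotient \(\lambda_i/\lambda_j\) with \(i\neq j\) is a root of unity, because an automorphism taking \(\lambda_i\) to \(\lambda\) takes this quotient to a number of modulus greater than one. Put \(V=V(A)\), and let \(G\) be the Galois group of \(A\), with Lie algebra \(\mathfrak g\).

\emph{Step 1: the system at infinity.} Define row vectors by \(R_0=(1,0,\ldots,0)\) and \(R_{j+1}(s)=R_j(s+1)A(s)\). If \(Y\) is the given solution, then \(f(n+j)=R_j(n)Y(n)\). A nontrivial relation \(\sum_{j=0}^lc_jR_j=0\) with \(c_j\in\Bbbk[s]\) therefore gives
\[\sum_{j=0}^lc_j(n)f(n+j)=0.\]
We divide by \(n^Df(n)\), where \(D=\max\deg c_j\), and let \(n\to\infty\). This yields a nonzero polynomial over \(\Bbbk\) of degree at most \(l\) which vanishes at \(\lambda\). So \(R_0,\ldots,R_{m-1}\) are independent, and for \(l=m\) we obtain a constant multiple of the minimal polynomial of \(\lambda\). We pass to the equivalent system given by the matrix with rows \(R_0,\ldots,R_{m-1}\). Then
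\[Y(n)=(f(n),\ldots,f(n+m-1))^T,\]
and \(A\) is a companion matrix whose limit \(A(\infty)\) exists and has the eigenvalues \(\lambda_1,\ldots,\lambda_m\).

Over \(\hat K=\C((1/s))\), the system is equivalent to \(\diag(a_1,\ldots,a_m)\) with \(a_j=\lambda_j+\mathcal O(1/s)\). Indeed, once \(A(\infty)\) has been brought to the form \(\Lambda=\diag(\lambda_1,\ldots,\lambda_m)\), a transformation \(I+Xs^{-l}\) adds \([X,\Lambda]\) to the coefficient of \(s^{-l}\) and leaves the earlier coefficients unchanged. So the off-diagonal terms can be removed successively. For \(u\in\hat K\setminus\{0\}\) we have \(u(s+1)/u(s)=1+\mathcal O(1/s)\), so first order systems with different values at infinity are inequivalent. Consequently:
\begin{itemize}
\item[(\(*\))] Every subsystem of \(A\) over \(\hat K\) is a sum of eigenlines of \(\Lambda\). Every subsystem of \(A\otimes A^*\) over \(\hat K\) is the sum of its intersections with the eigenspaces of \(X\mapsto\Lambda X\Lambda^{-1}\).
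\end{itemize}

\emph{Step 2: \(A\) is irreducible over \(K\).} By (\(*\)), a subsystem \(M\subset K^m\) determines a subset \(E(M)\) of \(\{\lambda_1,\ldots,\lambda_m\}\) with \(\dim M\) elements. Sums and intersections of subsystems correspond to unions and intersections. An automorphism \(\tau\) of \(\C\) over \(\Bbbk\) acts on the coefficients of \(K\) and \(\hat K\) and fixes \(A\), so \(E(\tau M)=\tau E(M)\).

Let \(M\) be a minimal nonzero subsystem, and let \(M_1,\ldots,M_l\) be its distinct conjugates. The sets \(E(M_i)\) are disjoint by minimality, and they cover all \(\lambda_j\) by transitivity. Hence \(A\) is equivalent to a direct sum of \(l\) conjugate systems. Since \(\tau\) fixes the integers, these systems have the same \(\nu\). All \(l\) diagonal blocks of \(T_N\) thus contribute to its leading coefficient, and \(l\leq\rho(A)=1\). So \(M=K^m\).

\emph{Step 3: \(\mathfrak g\) acts irreducibly on \(V\).} By Step 2 and Clifford's theorem, \(V\) is semisimple under \(G^0\). It suffices to show that the commutant of \(G^0\) in \(\End V\) consists of scalars. As \(G/G^0\) is cyclic, this commutant is a sum of characters of \(G\) of finite order. Each of them corresponds to a first order subsystem \(u(s+1)=a(s)u(s)\) of \(A\otimes A^*\) with
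\[a(s)^e=h(s+1)/h(s)\]
for some \(e\geq1\) and \(h\in K\). The value \(a(\infty)\) is a root of unity and is of the form \(\lambda_i/\lambda_j\), so it equals one. Moreover, \(a\) has equally many zeros and poles in each class modulo \(\mathbb Z\). It is therefore a product of factors \((s-\beta+j)/(s-\beta)\) with \(j\in\mathbb Z\), and hence of the form \(u(s+1)/u(s)\) with \(u\in K\). So all these characters are trivial, and the claim follows from Schur's lemma for \(G\).

\emph{Step 4: \(G\supset SL(V)\) in case (a), and \(G=Sp(V)\) in case (b).} The subrepresentation \(\mathfrak g\subset\End V\) corresponds to a subsystem \(\mathfrak G\) of \(A\otimes A^*\). Multiplication and trace of matrices are morphisms of systems. So \(\mathfrak G\) is a Lie algebra, and by Step 3 and Burnside's theorem it generates the full matrix algebra. The same holds for \(\hat{\mathfrak G}=\mathfrak G\otimes\hat K\).

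In case (a), statement (\(*\)) shows that \(\hat{\mathfrak G}\) is spanned by diagonal matrices and by some of the matrix units \(E_{ij}\), \(i\neq j\). The directed graph formed by these pairs \((i,j)\) is strongly connected, since otherwise a proper nonzero coordinate subspace would be invariant. From \([E_{ij},E_{jk}]=E_{ik}\) for \(i\neq k\) we see that all \(E_{ij}\) occur. Hence \(\hat{\mathfrak G}\) contains all matrices of trace zero, and \(\mathfrak g\supset\mathfrak{sl}(V)\).

In case (b), the group \(G\) preserves the symplectic form \(Y_1^T\Omega Y_2\) on \(V\). An irreducible Lie subalgebra of \(\mathfrak{sp}_4\) is semisimple, and it is either \(\mathfrak{sp}_4\) or \(\mathfrak{sl}_2\) acting on binary cubic forms. Suppose that \(\mathfrak g\) is the latter. Then \(\hat{\mathfrak G}\) is three-dimensional, traceless and absolutely irreducible, so it has the same description over an algebraic closure of \(\hat K\). By (\(*\)) it is normalized by \(\Lambda\). As all automorphisms of \(\mathfrak{sl}_2\) are inner, \(\Lambda\) is a multiple of the symmetric cube of a \(2\times2\) matrix. So the \(\lambda_j\), in some order, form a geometric progression whose ratio is not a root of unity. Then the square of a \(\lambda_j\) is a product of two of the others only for the two middle terms, which contradicts transitivity.

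Let \(H=SL(V)\) in case (a) and \(H=Sp(V)\) in case (b). Let \(\mathfrak h\) be its Lie algebra, and let \(A_{\mathfrak h}\) be the corresponding system. In case (a) we have \(\End V=\mathfrak h\oplus\C\). In case (b) we have \(\mathfrak h\cong\Sym^2V\) and \(V^*\cong V\). In both cases \eqref{RULES} gives
\begin{equation}\label{AD}
w(A)=\max\{0,\nu(A_{\mathfrak h})\}.
\end{equation}

\emph{Step 5: independence.} Suppose that \(\Phi(Y)=0\), where \(\Phi\) is a polynomial whose coefficients lie in the ring generated by the components of solutions of systems \(A_1,\ldots,A_l\) of width at most \(w\). Put \(V_i=V(A_i)\). Let \(\tilde G\) be the Galois group of \(A\oplus A_1\oplus\cdots\oplus A_l\), with Lie algebra
\[\tilde{\mathfrak g}\subset\End V\oplus\End V_1\oplus\cdots\oplus\End V_l.\]
Its projection to \(\End V\) is \(\mathfrak g\), which is \(\mathfrak h\) or \(\mathfrak h\oplus\C\). The intersection \(\mathfrak k=\tilde{\mathfrak g}\cap\End V\) is an ideal of \(\mathfrak g\), so it either consists of scalars or contains \(\mathfrak h\).

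In the first case, the traceless part of the first component maps \(\tilde{\mathfrak g}/\mathfrak k\) onto \(\mathfrak h\), while the other components embed \(\tilde{\mathfrak g}/\mathfrak k\) in \(\bigoplus_i\End V_i\). Both maps commute with \(\tilde G\). Thus \(A_{\mathfrak h}\) is a subquotient of \(\bigoplus_iA_i\otimes A_i^*\). Now \eqref{RULES} and \eqref{AD} give \(w(A)\leq w\), a contradiction.

Hence \(\tilde G\) contains \(H\), acting trivially on all \(V_i\). These automorphisms fix the coefficients of \(\Phi\) and move \(Y\) to every nonzero element of \(V\). So \(\Phi(Zy)=0\) for all \(y\in\C^m\setminus\{0\}\). As \(\mathcal S\) is a complex vector space, the polynomial \(\Phi(ZX)\in\mathcal S[X_1,\ldots,X_m]\) is zero. Since \(Z\) is invertible, \(\Phi=0\).
\end{proof}

\section{Auxiliary results}

The first lemma uses the method of Frobenius to relate the width to the logarithms in the solutions of a differential equation.

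\begin{lemma}\label{LOG}
Let \(e\geq1\), and let \(L\neq0\) be a linear differential operator over \(\C(t)\) which annihilates \(\sum g(n)t^n\). Suppose that all solutions of \(L\) in \(\C((t))[\log t]\) and in \(\C((1/t))[\log t]\) have degree less than \(e\) in \(\log t\). Then \(g\) has width at most \(2e\).
\end{lemma}

\begin{proof}
After multiplication by a rational function we have \(L=\sum_{j=0}^mt^jc_j(t\frac d{dt})\), with polynomials \(c_j\) and \(c_0c_m\neq0\). Then \(\sum_jc_j(n-j)g(n-j)=0\). If \(m=0\), then \(g=0\) in \(\mathcal S\). Otherwise, let \(A\) be the companion system of this recurrence for the vector \((g(n),\ldots,g(n-m+1))^T\).

Fix \(N\) and a vector \(Y_0\in\C^m\). Define \(u_n\in K\) by \((u_{-N},\ldots,u_{-N-m+1})^T=Y_0\), by \(u_n=0\) for \(n\leq-N-m\), and by
\begin{equation}\label{DEF}
\sum_{j=0}^mc_j(s+n-j)u_{n-j}(s)=0
\end{equation}
for \(n>-N\). Then \(T_N(s)Y_0=(u_N,\ldots,u_{N-m+1})^T\). The orders of the poles of the \(u_n\) at \(s=0\) are bounded, because \(c_0(n)\neq0\) for large \(n\). Let \(k\) be the largest of them, and suppose that \(k\geq1\). Using \(t^s=\exp(s\log t)\), we expand
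\[y=\sum_nu_n(s)t^{n+s}\]
as a Laurent series in \(s\) with coefficients in \(\C((t))[\log t]\). By \eqref{DEF}, the series \(Ly\) is a finite sum of powers \(t^{n+s}\) with coefficients in \(\C[s]\), so it has no pole at \(s=0\). The coefficient of \(s^{-1}\) in \(y\) is therefore a solution of \(L\). Its degree in \(\log t\) is exactly \(k-1\). Hence \(k\leq e\), and \(\nu(A)\leq e\).

To estimate \(T_N^{-1}\), we prescribe \((u_N,\ldots,u_{N-m+1})^T=Y_0\), put \(u_n=0\) for \(n>N\), and impose \eqref{DEF} for \(n\leq N\). The same argument, with \(c_m\) in place of \(c_0\) and with series in \(1/t\), gives \(\nu(A^*)\leq e\).
\end{proof}

For the next lemma we quote the local monodromy theorem for open varieties, due to Deligne and Katz (see \cite[Section 14]{Katz}). Let \(X\) be a smooth projective variety over \(\C(t)\), and let \(D\) be a divisor with simple normal crossings. Then the Gauss--Manin connection on \(H^e_{dR}(X\setminus D)\) is regular singular at every point of the Riemann sphere. The size of the Jordan blocks of each local monodromy is at most the number of indices \(j\in\{0,\ldots,e\}\) with \(H^j(X,\Omega^{e-j}(\log D))\neq0\). The connection between diagonals and this cohomology is due to Christol \cite{Christol}, and the sharp bound for their monodromy at the origin is due to Harder and Kramer-Miller \cite{HKM}. We need it at infinity as well.

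\begin{lemma}\label{DIAG}
A diagonal in \(d\geq2\) variables has width at most \(2d-2\). In particular, \(\mathcal H_d\) is generated by sequences of width at most \(2d-2\).
\end{lemma}

\begin{proof}
Let \(F(t)\) be the diagonal of \(R\), and put \(e=d-1\). For small \(\epsilon\) and \(|t|<\epsilon^d\) we have
\[F(t)=\frac1{(2\pi i)^e}\int\limits_{|x_1|=\cdots=|x_e|=\epsilon}R\Bigl(x_1,\ldots,x_e,\frac t{x_1\cdots x_e}\Bigr)\frac{dx_1\cdots dx_e}{x_1\cdots x_e}.\]
Let \(U\) be the affine \(e\)-space over \(\C(t)\) with the coordinate hyperplanes and the zeros of the denominator of \(R\) removed. Let \(L\) be the operator of least order which annihilates the class of the integrand in \(H^e_{dR}(U)\). Exact forms integrate to zero, so \(LF=0\).

By resolution of singularities, \(U=X\setminus D\) with \(X\) and \(D\) as above. The variety \(X\) is rational, so \(H^e(X,\mathcal O_X)=0\). Thus \(L\), which defines a submodule of \(H^e_{dR}(U)\), is regular singular at \(0\) and \(\infty\), with Jordan blocks of size at most \(e\). At a regular singular point formal solutions converge, and a solution of degree \(k\) in \(\log t\) produces a Jordan block of size at least \(k+1\). So Lemma \ref{LOG} applies.
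\end{proof}

\begin{remark}
The statements about the grade need only the case of an algebraic series, and there the monodromy theorem can be avoided. The solutions of the minimal operator are spanned by the branches of the series, and their Puiseux expansions contain no logarithms.
\end{remark}

We now determine the invariants of Section 2 for binomial sums.

\begin{lemma}\label{CONT}
Let \(a\geq1\) and \(b\geq0\) be integers with \(m=a+b\geq2\), and let \(z\in\C\setminus\{0,(-1)^a\}\). Then
\[f(n)=\sum_{k=0}^n\binom nk^a\binom{n+k}k^bz^k\]
is the first component of a solution of a system \(A\in GL_m(\Q(z)(s))\) with \(\rho(A)=1\) and \(w(A)=2m-2\). For \(a=b=2\), this system satisfies condition (b) of Theorem \ref{CRIT}.
\end{lemma}

\begin{proof}
Put \(\vartheta=\xi\frac d{d\xi}\) and \(L_{s,u}=\vartheta^m-\xi(s-\vartheta)^a(u+1+\vartheta)^b\). For \(0<\xi<1\) and small \(\eta\) let
\[y_{s,u}=\sum_{k=0}^\infty\xi^{k+\eta}\prod_{i=0}^{k-1}\frac{(s-\eta-i)^a(u+\eta+i+1)^b}{(\eta+i+1)^m}.\]
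Then \(L_{s,u}y_{s,u}=\eta^m\xi^\eta\). So the coefficients \(y_0,\ldots,y_{m-1}\) of \(\eta^0,\ldots,\eta^{m-1}\) in \(y_{s,u}\) are solutions of \(L_{s,u}\). They are entire in \((s,u)\), and they are independent for all \((s,u)\), since
\begin{equation}\label{FROB}
y_j=\frac{(\log\xi)^j}{j!}+\mathcal O(\xi|\log\xi|^j),\qquad\xi\to0.
\end{equation}
We continue them to \(\xi=z\) along a fixed path avoiding the singular points \(0\) and \((-1)^a\). The Wronskian matrix \(W(s,u)=(\vartheta^iy_j)_{0\leq i,j<m}\) at \(\xi=z\) is then entire and everywhere invertible. Put \(W(s)=W(s,s)\). The upper left entry of \(W(n)\) is \(f(n)\).

A termwise comparison shows that
\[(s-\vartheta)^ay_{s,s}=(s-\eta)^ay_{s-1,s},\qquad(s+\vartheta)^by_{s-1,s-1}=(s+\eta)^by_{s-1,s}.\]
We apply \(\vartheta^i\), compare the coefficients of \(\eta^j\) for \(0\leq i,j<m\), and eliminate the higher derivatives on the left by means of \(L_{s,s}\) and \(L_{s-1,s-1}\). This gives matrices \(C_1,C_2\) over \(\Q(z)[s]\) with
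\[C_1(s)W(s)=W(s-1,s)(sI-J)^a,\qquad C_2(s)W(s-1)=W(s-1,s)(sI+J)^b,\]
where \(J\) is the nilpotent Jordan block with ones above the diagonal. In particular, \(C_1\) and \(C_2\) are invertible over \(\Q(z)(s)\). We define \(A\) by \(A(s-1)=s^{a-b}C_1(s)^{-1}C_2(s)\), so that
\begin{equation}\label{FACT}
A(s-1)=W(s)\,\mu(J/s)\,W(s-1)^{-1},\qquad\mu(x)=\frac{(1+x)^b}{(1-x)^a}.
\end{equation}
As \(\mu(J/s)\) fixes the first unit vector, the first column of \(W(n)\) is a solution of the system.

By \eqref{FACT}, the matrix \(A(s-1)\) is regular and invertible for \(s\neq0\). So \(T_N\) differs from \(\mu(J/s)\) by factors which are holomorphic and invertible at the origin. The coefficient of \(x^{m-1}\) is positive both in \(\mu(x)\) and in \(1/\mu(-x)=(1+x)^a(1-x)^{-b}\). Hence the leading terms of \(\mu(J/s)\) and of its inverse are nonzero multiples of \(s^{1-m}J^{m-1}\). This proves \(\rho(A)=1\) and \(w(A)=2m-2\).

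Now let \(a=b=2\) and \(\sigma=s(s+1)\). Then
\[L_{s,s}=\vartheta^2(1-\xi)\vartheta^2+2\sigma\,\vartheta\xi\vartheta-\sigma^2\xi.\]
With primes denoting \(\vartheta\), the skew-symmetric expression
\[[g,h]=g\bigl((1-\xi)h''\bigr)'-h\bigl((1-\xi)g''\bigr)'-(1-\xi)(g'h''-h'g'')+2\sigma\xi(gh'-hg')\]
satisfies \([g,h]'=gL_{s,s}h-hL_{s,s}g\), so it is constant on solutions. Letting \(\xi\to0\) in \eqref{FROB} and its derivatives, we find that \([y_i,y_j]\) equals \((-1)^i\) for \(i+j=3\) and vanishes otherwise. Let \(\Omega_0\) be the matrix of these values. Let \(\Omega(s)\) be the matrix of the form at \(\xi=z\) in the coordinates \((g,g',g'',g''')\). Its entries are polynomials in \(s\), and \(W(s)^T\Omega(s)W(s)=\Omega_0\). From \(J^T\Omega_0=-\Omega_0J\) and \(\mu(-x)\mu(x)=1\) we see that \(\mu(J/s)\) preserves \(\Omega_0\). Condition (b) now follows from \eqref{FACT}.
\end{proof}

The last lemma prepares the use of \eqref{MSP} for the binomial polynomials. Their asymptotic behavior was found by Abel, Gawronski and Neuschel \cite{Abel}; we include a short derivation of the part we need.

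\begin{lemma}\label{EST}
Let \(m=r+1\geq2\), and let \(v\neq0\) satisfy \(|\arg v|<\pi/m\). Then the modulus of
\[P(\phi)=\bigl(1+ve^{-i(\phi_1+\cdots+\phi_r)}\bigr)\prod_{j=1}^r\bigl(1+ve^{i\phi_j}\bigr)\]
attains its maximum on \([-\pi,\pi]^r\) only at the origin.
\end{lemma}

\begin{proof}
Put \(\psi_j=\arg v+\phi_j\) for \(1\leq j\leq r\) and \(\psi_0=\arg v-\phi_1-\cdots-\phi_r\). These angles are subject only to the condition that their sum be \(m\arg v\) modulo \(2\pi\). With \(c=2|v|/(1+|v|^2)\), the function \(|P|^2\) is a positive multiple of \(\prod_{j=0}^r(1+c\cos\psi_j)\). If two of the angles are \(\beta+\delta\) and \(\beta-\delta\), their factors have the product
\[1+2c\cos\beta\cos\delta+c^2(\cos^2\delta-\sin^2\beta),\]
which is strictly convex in \(\cos\delta\). At a maximum all factors are positive, so \(\cos\delta=\pm1\). Thus all angles agree modulo \(2\pi\), and their common value is \(\arg v+2\pi l/m\) for some integer \(l\). Since \(|\arg v|<\pi/m\), its cosine is largest exactly when \(m\) divides \(l\).
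\end{proof}

\section{Main Results}

We begin with the Apéry numbers.

\begin{theorem}\label{MAIN1}
The sequences \((b_n)\) and \((b_{n+1})\) are algebraically independent over \(\mathcal H_3\). In particular, the diagonal \(\sum b_nt^n\) has infinite Hadamard grade, and it is not a finite sum of series of finite grade.
\end{theorem}

\begin{proof}
By \eqref{Rec}, the vector \((b_n,b_{n-1})^T\) solves the system
\[A(s)=\begin{pmatrix}\dfrac{(2s+1)(17s^2+17s+5)}{(s+1)^3}&-\dfrac{s^3}{(s+1)^3}\\[2ex]1&0\end{pmatrix}.\]
This matrix is regular and invertible at all integers except \(0\) and \(-1\), and we have
\[A(s)A(s-1)=\frac1{s^3}\begin{pmatrix}-25&5\\-5&1\end{pmatrix}+\mathcal O(s^{-2}),\qquad\det\bigl(A(s)A(s-1)\bigr)=\frac{(s-1)^3}{(s+1)^3}.\]
Hence \(\nu(A)=3\) and \(\rho(A)=1\). The determinant is regular and nonzero at the origin, so the inverse matrix also has a pole of order three, and \(w(A)=6\).

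By \eqref{Cohen}, which is the case \(z=1\) of \eqref{Neu}, the saddle value is \(\lambda=17+12\sqrt2\). It has degree two over \(\Q\), and its conjugate is \(1/\lambda\). So Theorem \ref{CRIT} applies with condition (a) and \(w=4\), and Lemma \ref{DIAG} gives the independence. The other assertions follow because \((b_n)\notin\mathcal H_2\).
\end{proof}

For the Apéry polynomials the system has order four. We do not need to write it down, since \eqref{Neu} supplies its behavior at infinity.

\begin{theorem}\label{MAIN2}
Let \(z\in\C\setminus(-\infty,0]\), and suppose that neither \(z\) nor \(z(z-1)\) is a square in \(\Q(z)\). This holds, for instance, if \(z\) is transcendental or a positive integer which is not a square. Then \((B_n(z)),\ldots,(B_{n+3}(z))\) are algebraically independent over \(\mathcal H_3\).
\end{theorem}

\begin{proof}
Let \(\Bbbk=\Q(z)\). The norm of \(z+\sqrt z\) from \(\Bbbk(\sqrt z)\) to \(\Bbbk\) is \(z(z-1)\), so \(\sqrt{z+\sqrt z}\) generates a field of degree four over \(\Bbbk\). By \eqref{Neu}, the saddle value is
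\[\lambda=\gamma^2,\qquad\gamma=1+2\sqrt z+2\sqrt{z+\sqrt z}.\]
Its images under the four embeddings of this field are \(\gamma^{\pm2}\) and \(\tilde\gamma^{\pm2}\), where
\[\gamma+\gamma^{-1}=2(1+2\sqrt z),\qquad\tilde\gamma+\tilde\gamma^{-1}=2(1-2\sqrt z).\]
An equation \(x+x^{-1}=2u\) implies \(|x|+|x|^{-1}=|u-1|+|u+1|\). Since \(\Re\sqrt z>0\), we obtain
\[|\gamma|+|\gamma|^{-1}=2|\sqrt z|+2|1+\sqrt z|>2|\sqrt z|+2|1-\sqrt z|=|\tilde\gamma|+|\tilde\gamma|^{-1}.\]
Moreover, \(|\gamma|\geq\Re\gamma>1\). So \(\lambda\) is larger in modulus than its other three images, and in particular it has degree four. As \(z\neq1\), Lemma \ref{CONT} provides a system with \(\rho(A)=1\) and \(w(A)=6\) which satisfies condition (b). The assertion follows from Theorem \ref{CRIT} and Lemma \ref{DIAG}.
\end{proof}

Finally, we show that every additional variable produces diagonals which are transcendental over all the earlier ones.

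\begin{theorem}\label{MAIN3}
Let \(r\geq2\), \(m=r+1\) and \(\omega=e^{2\pi i/m}\). Let \(z\in\C\setminus(-\infty,0]\), and suppose that \(X^m-z\) is irreducible over \(\Q(z,\omega)\). This holds, for instance, if \(z\) is transcendental or a prime not dividing \(m\). Then we have:
\begin{itemize}
\item[(i)] The sequence \((Q_n^{(r)}(z))\) is a diagonal in \(r+1\) variables.
\item[(ii)] The sequences \((Q_n^{(r)}(z)),\ldots,(Q_{n+r}^{(r)}(z))\) are algebraically independent over \(\mathcal H_r\).
\end{itemize}
In particular, all inclusions \(\mathcal H_2\subset\mathcal H_3\subset\cdots\) are strict.
\end{theorem}

\begin{proof}
The two examples follow from Eisenstein's criterion, since a prime not dividing \(m\) is unramified in \(\Q(\omega)\). By the binomial theorem, the sequence in (i) is the diagonal of
\[\frac1{1-x_{r+1}(z+x_1\cdots x_r)(1+x_1)\cdots(1+x_r)}.\]

For (ii), let \(v\) be the principal \(m\)-th root of \(z\). As a polynomial in \(z\), the sum \(Q_n^{(r)}(z)\) is an iterated Hadamard product of \((1+z)^n\) with itself. The corresponding integral is
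\[Q_n^{(r)}(z)=\frac1{(2\pi)^r}\int\limits_{[-\pi,\pi]^r}P(\phi)^n\,d\phi,\]
with \(P\) as in Lemma \ref{EST}, as one checks by expanding the \(m\) factors. On a small cube about the origin we can write \(P=e^{-p}\), and differentiation gives
\[\grad p(0)=0,\qquad\Hess p(0)=\frac1{2+v+v^{-1}}\,(1+\delta_{ij})_{1\leq i,j\leq r}.\]
The matrix \((1+\delta_{ij})\) is positive definite with determinant \(m\), and the scalar factor has positive real part because \(\Re v>0\). By Lemma \ref{EST}, formula \eqref{MSP} applies on the small cube, and the rest of the integral is exponentially smaller. Hence
\[Q_n^{(r)}(z)\sim c\,n^{-r/2}(1+v)^{mn}\]
with a constant \(c\neq0\).

Let \(\Bbbk=\Q(z,\omega)\). The images of the saddle value \((1+v)^m\) under the \(m\) embeddings of \(\Bbbk(v)\) are
\[\lambda_j=(1+\omega^jv)^m,\qquad j\in\mathbb Z/m\mathbb Z,\]
which are the values of \(P\) at the saddle points \(\phi_1=\cdots=\phi_r=2\pi j/m\). Since \(|\arg v|<\pi/m\), we have \(|\lambda_0|>|\lambda_j|\) for \(j\neq0\). In particular, \(\lambda_0\) has degree \(m\).

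To check condition (a), suppose that \(\lambda_i/\lambda_j=\lambda_k/\lambda_l\) with \(i\neq j\). Then, for some \(h\),
\[(1+\omega^iv)(1+\omega^lv)=\omega^h(1+\omega^jv)(1+\omega^kv).\]
As \(v\) has degree \(m\geq3\) over \(\Bbbk\), this is an identity of quadratic polynomials in \(v\). Comparing their zeros gives \(i=k\) and \(j=l\).

Our assumptions exclude \(z=\pm1\). So Lemma \ref{CONT}, with \(a=m\) and \(b=0\), provides a system with \(\rho(A)=1\) and \(w(A)=2r\). By Lemma \ref{DIAG}, the ring \(\mathcal H_r\) is generated by sequences of width at most \(2r-2\), and Theorem \ref{CRIT} completes the proof.
\end{proof}

\begin{remark}
For \(r=2\) and \(z=2\) we obtain the integer sequence \(\sum_k\binom nk^32^k\), a diagonal in three variables of infinite grade. This number of variables is the least possible, as diagonals in two variables are algebraic. On the other hand, hypergeometric terms have width zero, so the method does not decide the grade of the hypergeometric example of Rivoal and Roques.
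\end{remark}

\begin{thebibliography}{99}
\bibitem{Abel} U. Abel, W. Gawronski, T. Neuschel, Binomial polynomials, Comput. Methods Funct. Theory 13 (2013), 163--180.
\bibitem{AM} J.-P. Allouche, M. Mendès France, Hadamard grade of power series, J. Number Theory 131 (2011), 2013--2022.
\bibitem{Apery} R. Apéry, Irrationalité de \(\zeta(2)\) et \(\zeta(3)\), Astérisque 61 (1979), 11--13.
\bibitem{Christol} G. Christol, Diagonales de fractions rationnelles et équations de Picard--Fuchs, Groupe de travail d'analyse ultramétrique 12 (1984/85).
\bibitem{Deligne} P. Deligne, La conjecture de Weil pour les surfaces K3, Invent. Math. 15 (1972), 206--226.
\bibitem{Furstenberg} H. Furstenberg, Algebraic functions over finite fields, J. Algebra 7 (1967), 271--277.
\bibitem{HKM} A. Harder, J. Kramer-Miller, On the diagonal and Hadamard grades of hypergeometric functions, arXiv preprint, 2025.
\bibitem{Hoeij} M. van Hoeij, Finite singularities and hypergeometric solutions of linear recurrence equations, J. Pure Appl. Algebra 139 (1999), 109--131.
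\bibitem{Katz} N. M. Katz, Nilpotent connections and the monodromy theorem: applications of a result of Turrittin, Publ. Math. IHÉS 39 (1970), 175--232.
\bibitem{KatzESDE} N. M. Katz, Exponential Sums and Differential Equations, Ann. of Math. Studies 124, Princeton University Press, 1990.
\bibitem{Neuschel} T. Neuschel, Apéry polynomials and the multivariate saddle point method, Constr. Approx. 40 (2014), 487--507.
\bibitem{Poorten} A. van der Poorten, A proof that Euler missed\ldots{} Apéry's proof of the irrationality of \(\zeta(3)\), Math. Intelligencer 1 (1978/79), 195--203.
\bibitem{PS} M. van der Put, M. F. Singer, Galois Theory of Difference Equations, Lecture Notes in Math. 1666, Springer, 1997.
\bibitem{RR} T. Rivoal, J. Roques, Hadamard products of algebraic functions, J. Number Theory 145 (2014), 579--603.
\bibitem{Singer} M. F. Singer, Solving homogeneous linear differential equations in terms of second order linear differential equations, Amer. J. Math. 107 (1985), 663--696.
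\bibitem{Straub} A. Straub, Multivariate Apéry numbers and supercongruences of rational functions, Algebra Number Theory 8 (2014), 1985--2008.
\end{thebibliography}

\end{document}
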